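\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Hh}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I_\ell}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathsf B}
\newcommand{\W}{\mathsf W}
\newcommand{\Z}{\mathsf Z}
\newcommand{\sP}{\mathsf P}
\newcommand{\dd}{\mathsf d}
\newcommand{\se}{\mathsf e}
\newcommand{\sw}{\mathsf w}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1: #2.}}

\title[Nonlinear Vlasov-Poisson-Fokker-Planck system]{Exponential convergence to equilibrium for the nonlinear Vlasov-Poisson-Fokker-Planck system with large initial data}
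\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the free energy of the repulsive Vlasov-Poisson-Fokker-Planck system in a confining potential decays exponentially, in any dimension, for any mass and for any initial datum with finite free energy. The rate is constructive, independent of the solution and uniform in the diffusion limit. For the potential $|x|^\alpha$, the result holds if $\alpha\ge2$ and fails if $1<\alpha<2$. The proof combines hypocoercivity in Wasserstein distance with a new space-time estimate, which shows that the repulsion prevents the electrostatic energy from concentrating.
\end{abstract}
\keywords{Vlasov-Poisson-Fokker-Planck system, confinement, free energy, hypocoercivity, optimal transport, rate of convergence, diffusion limit}
\subjclass[2020]{Primary: 82C40. Secondary: 35B40; 35Q83; 35Q84; 49Q22.}
\maketitle

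\section{Introduction and main results}

Charged particles which repel each other, are trapped by an external potential $V$ and collide with a thermal bath obey the \emph{Vlasov-Poisson-Fokker-Planck system}
\begin{equation}\label{VPFP}\tag{VPFP}
\begin{gathered}
\partial_tf+v\cdot\nabla_xf-\nabla_x(V+\phi)\cdot\nabla_vf=\gamma\,\nabla_v\cdot(\nabla_vf+v\,f)\,,\\
\phi=G*\rho\,,\qquad\rho=\int_{\R^d}f\,dv\,.
\end{gathered}
\end{equation}
Here $(t,x,v)\in\R^+\times\R^d\times\R^d$, $G$ is the fundamental solution of $-\Delta$ and $\gamma>0$ is the friction coefficient. The equilibrium of mass $M>0$ is
\[
f_\star=\mu(x)\,\M(v)\,,\quad\mu=e^{-V-\phi_\star}\,,\quad\nabla\phi_\star=\nabla G*\mu\,,\quad\M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}\,.
\]
In~\cite{ADLT}, L.~Addala, J.~Dolbeault, X.~Li and M.L.~Tayeb proved exponential decay for the system \emph{linearized} around $f_\star$, when $V(x)=|x|^\alpha$ with $\alpha>1$, and deduced a nonlinear result for $d=1$. They singled out as a long standing open question the rate of convergence of~\eqref{VPFP} for large data when $d=2$ or $d=3$. We answer this question in all dimensions, for potentials which grow at least quadratically.

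We measure the distance to equilibrium by the \emph{free energy}, to which we associate its \emph{dissipation}:
\[
\F=\iint f\log\frac f{f_\star}+\frac12\int|\nabla\psi|^2\,,\quad\psi=G*(\rho-\mu)\,,\qquad\D=\iint f\,\Big|\nabla_v\log\frac f\M\Big|^2\,.
\]
If $f=(1+h)f_\star$, then $\F$ is bounded by the squared norm $\|h\|^2=\iint h^2f_\star+\int|\nabla\psi|^2$ of~\cite{ADLT}, and $\frac12\|h\|^2$ is its quadratic part. We also have $\|f-f_\star\|_1^2\le2M\F$. Our assumptions on $V$ are
\begin{gather}
V\in C^2(\R^d)\,,\quad V\ge0\,,\quad\Hess\,V\ge-\,C\,\Id\,,\quad(1+|x|)\,|\nabla V|\le C\,(1+V)\,,\label{V1}\tag{V1}\\
e^{-V}dx\ \mbox{is a finite measure which satisfies a logarithmic Sobolev inequality}.\label{V2}\tag{V2}
\end{gather}
They hold for $V(x)=|x|^\alpha$ with $\alpha\ge2$, and they allow for several wells. We work with the \emph{free energy solutions} defined in Section~\ref{Sec:Sol}. These are the renormalized solutions which satisfy the balance of mass and momentum and the free energy inequality, as classical solutions with enough decay do.

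\begin{theorem}\label{Thm:Main}
Let $d\ge1$, $M>0$, and assume~\eqref{V1}--\eqref{V2}. There is a constant $\lambda>0$, depending only on $d$, $M$ and $V$, such that for any $\gamma>0$, any free energy solution of~\eqref{VPFP} with mass $M$ satisfies
\begin{equation}\label{Decay}
\F(t)\le e^{\,1-\lambda\min\{\gamma,1/\gamma\}\,t}\,\F(0)\quad\forall\,t\ge0\,.
\end{equation}
\end{theorem}

Neither the mass nor $\F(0)$ has to be small, and $\lambda$ is obtained by explicit estimates. In the parabolic scaling, the system becomes
\begin{equation}\label{VPFPeps}
\varepsilon\,\partial_tf+v\cdot\nabla_xf-\nabla_x(V+\phi)\cdot\nabla_vf=\tfrac1\varepsilon\,\nabla_v\cdot(\nabla_vf+v\,f)\,,\quad\phi=G*\rho\,,
\end{equation}
and we obtain a nonlinear counterpart of~\cite[Theorem~2]{ADLT}.

\begin{corollary}\label{Cor:Diff}
Under the assumptions of Theorem~\ref{Thm:Main} and with the same $\lambda$, the free energy solutions of~\eqref{VPFPeps} satisfy $\F(t)\le e^{1-\lambda t}\,\F(0)$ for any $\varepsilon\in(0,1]$.
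\end{corollary}

The dependence on $\gamma$ and the restriction $\alpha\ge2$ are both sharp.

\begin{proposition}\label{Prop:Opt}
{\rm (i)} If $V(x)=|x|^2$, then~\eqref{Decay} fails for any $\lambda>8$ and any $\gamma>0$.

{\rm (ii)} Let $V(x)=|x|^\alpha$ with $1<\alpha<2$. There are bounded initial data with finite free energy such that $\int|x|^2\rho(0)=\infty$. No free energy solution with such a datum satisfies $\F(t)=O(t^{-p})$ for some $p>1$.
\end{proposition}

In the physical dimensions, Theorem~\ref{Thm:Main} covers the usual weak solutions, whose definition is recalled in Section~\ref{Sec:Weak}.

\begin{corollary}\label{Cor:Weak}
If $d\le3$ and~\eqref{V1}--\eqref{V2} hold, then every bounded weak solution of~\eqref{VPFP} is a free energy solution and therefore satisfies~\eqref{Decay}.
\end{corollary}

Convergence to $f_\star$ for large data, without a rate, goes back to F.~Bouchut and J.~Dolbeault~\cite{BD,D99}. To our knowledge, all rates known for $d\ge2$ are perturbative. F.~H\'erau and L.~Thomann~\cite{HT} assume a small coupling, and M.~Herda and L.M.~Rodrigues~\cite{HR} work on the torus with a large Debye length. G.~Toshpulatov~\cite{To} and P.~Gervais and M.~Herda~\cite{GH} allow any mass, but their data are close to $f_\star$ in a weighted Sobolev norm. Global rates are known for smooth interactions~\cite{CLRW} and for displacement convex ones~\cite{Mo}. The Coulomb interaction is neither of the two when $d\ge2$.

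The $\mathrm L^2$ method of~\cite{DMS}, on which~\cite{ADLT} relies, has a nonlinear version due to J.~Lu~\cite{Lu}, which was developed further by B.~Li and J.~Lu~\cite{LiLu} and by P.~Monmarch\'e~\cite{Mo}. It consists in differentiating twice in time the squared Wasserstein distance from $\rho$ to a fixed measure. We borrow this idea, but the target measure is chosen at each time by a minimization, as in~\cite{JKO}. D.~Serre~\cite{Se} observed that a repulsive force is the divergence of a nonnegative tensor, and obtained space-time estimates of the density by compensated integrability, a method based on Brenier maps. Our estimate of the field is in the same spirit.

The proof has three parts. We first project $\rho$ on the set of densities below a fixed level, and show that the electrostatic energy carried by high densities is negligible on average in time. We then use one step of the scheme of~\cite{JKO} as a target. This gives decay when $\F$ is small or large. In the intermediate range, the renormalized equation shows that a solution which dissipates little is close to equilibrium in a weak sense.

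Section~\ref{Sec:Setting} contains the functional setting and Section~\ref{Sec:Abstract} the abstract hypocoercivity estimate. Theorem~\ref{Thm:Main} is proved in Section~\ref{Sec:Proof}, Corollary~\ref{Cor:Diff} and Proposition~\ref{Prop:Opt} in Section~\ref{Sec:Diff}, and Corollary~\ref{Cor:Weak} in Section~\ref{Sec:Weak}.

Throughout, $\Gamma:=\max\{\gamma,1/\gamma\}$. Positive constants $C$ and $c$ depend only on $d$, $M$ and $V$, and on their subscripts if any. They never depend on $\gamma$. The symbol $\int_s^t$ denotes an integral in time. For densities of mass $M$, $\W_1$ and $\W_2$ are the Wasserstein distances, $\Hh(\rho|\nu)=\int\rho\log(\rho/\nu)$, and
\[
\dd(\rho,\nu):=\sup\Big\{\int\varphi\,(\rho-\nu)\,:\,|\varphi|\le1\,,\ |\nabla\varphi|\le1\Big\}\le2M\,.
\]

\section{Functional setting}\label{Sec:Setting}

\subsection{The Poisson kernel}

Recall that $\nabla G(z)=-z/(|\mathbb S^{d-1}|\,|z|^d)$. Let $\theta$ be the convolution square of a smooth radial probability density supported in $B_{1/2}$. For $\ell\in(0,1]$, set $\theta_\ell=\ell^{-d}\theta(\cdot/\ell)$, $G_\ell=\theta_\ell*G$ and $S_\ell=G-G_\ell$. Then $G_\ell\le G$, and $\nabla G_\ell$ and $\Hess\,G_\ell$ are bounded by some constant $A_\ell$. By Newton's theorem, $\nabla S_\ell$ is the product of $\nabla G$ by a radial function with values in $[0,1]$ and support in $\overline B_\ell$. From this and from the Fourier transform, we get
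\begin{equation}\label{Short}
\|\nabla S_\ell\|_1\le\ell\,,\qquad\|\nabla S_\ell*g\|_2\le C\,\|g\|_{\mathrm H^{-1}}\,.
\end{equation}
If $\rho$ and $\nu$ have mass $M$ and finite second moments, the quadratic form $\I(\sigma):=\int\sigma\,G_\ell*\sigma$ satisfies
\begin{equation}\label{Long}
0\le\I(\rho-\nu)\le\min\big\{\|\nabla G*(\rho-\nu)\|_2^2\,,\ M A_\ell\,\W_2^2(\rho,\nu)\big\}\,.
\end{equation}
We write $\|g\|_{\mathrm H^{-1}}^2=\int g\,\mathsf k*g$, where $\mathsf k>0$ is the Bessel kernel. It satisfies $|z|^{2-d}\le C\,\mathsf k(z)$ for $|z|\le1$, and $G\le C\,(1+\mathsf k)$.

For a Lipschitz vector field $\zeta$, let
\[
\B(g,h;\zeta):=\frac12\iint\nabla G(x-y)\cdot\big(\zeta(x)-\zeta(y)\big)\,g(x)\,h(y)\,dx\,dy\,,
\]
and let $\B_\ell$ be the same expression with $S_\ell$ in place of $G$. Thus $\B(\rho,\rho;\zeta)$ is the symmetrized form of $\int\rho\,\zeta\cdot\nabla\phi$. Since the force is repulsive, if $\nabla\zeta\le\Id$ and $g,h\ge0$, then
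\begin{equation}\label{Rep}
\B(g,h;\zeta)\ge-\,C\iint\frac{g(x)\,h(y)}{|x-y|^{d-2}}\,,\qquad\B_\ell(g,h;\zeta)\ge-\,C\iint_{|x-y|\le\ell}\frac{g(x)\,h(y)}{|x-y|^{d-2}}\,.
\end{equation}

\subsection{The stationary solution}

By~\eqref{V1}, $V$ and $\nabla V$ have polynomial growth, and $1+V$ varies by a bounded factor on unit balls. By~\eqref{V2} and Herbst's argument~\cite{BGL}, $e^{c|x|^2-V}$ is integrable. Hence $V\ge c\,|x|^2-C$. For such a potential, the equilibrium of mass $M$ exists and is unique: see~\cite{D99} and~\cite[Section~3.2]{ADLT}.

Since $\phi_\star\ge-\,C\,(1+|x|)$, we have $\mu\,e^{V/4}\in\mathrm L^1\cap\mathrm L^\infty$. It follows that $\nabla\phi_\star$ is bounded, that $\nabla\mu\in\mathrm L^1\cap\mathrm L^\infty$, and that $\Hess\,\phi_\star=\nabla G*\nabla\mu$ is bounded and continuous. So $W_\star:=V+\phi_\star$ satisfies $\Hess\,W_\star\ge-\,\kappa_\star\Id$ for some $\kappa_\star\ge0$.

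A logarithmic Sobolev inequality is preserved when a Lipschitz function is added to the potential~\cite{AS}, and it implies Talagrand's inequality~\cite{OV}. Hence there is $\lambda_\star>0$ such that
\begin{equation}\label{LSI}
\lambda_\star^2\,\W_2^2(\rho,\mu)\le2\,\lambda_\star\,\Hh(\rho|\mu)\le\int\rho\,\Big|\nabla\log\frac\rho\mu\Big|^2\,.
\end{equation}

\subsection{The free energy}

Let $j=\int v\,f\,dv$, $P=\int v\otimes v\,f\,dv$, $\Hh=\Hh(\rho|\mu)$ and $\Hh_v=\iint f\log\frac f{\rho\M}$, so that $\F=\Hh_v+\Hh+\frac12\|\nabla\psi\|_2^2$. The Gaussian logarithmic Sobolev and Csisz\'ar-Kullback inequalities give
\begin{equation}\label{Micro}
\int\frac{|j|^2}\rho\le2\,\Hh_v\le\D\,,\qquad\|f-\rho\,\M\|_1^2\le M\,\D\,.
\end{equation}
Let $0\le\omega(x)\le1$. Young's inequality $f\,g\le f\log(f/f_\star)-f+f_\star\,e^g$, used with $g=\frac14\,\omega\,(1+|v|^2+V)$, shows that
\begin{equation}\label{Young}
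\iint\omega\,\big(1+|v|^2+V\big)\,f\le4\,\F+C\min\{1,\|\omega\|_1\}\,.
\end{equation}
For $K\ge K_0:=2\,\|\mu\|_\infty$, we split $\rho=\rho_1+\rho_2$ and define
\[
\rho_1=(\rho-K)_+\,,\quad\rho_2=\min\{\rho,K\}\,,\quad m_K=\int\rho_1\,,\quad\E_K=\|\rho_1\|_{\mathrm H^{-1}}^2\,.
\]
The function $z\log z-z+1$ is at least $(\sqrt z-1)^2$, and at least $\frac14\,z\log z$ if $z\ge2$. Hence
\begin{equation}\label{Split}
m_K\le\frac{4\,\Hh}{\log(2K/K_0)}\,,\qquad\|\rho_2-\mu\|_2^2\le4\,K\,\Hh\,.
\end{equation}
In Fourier variables, $\|\rho-\mu\|_{\mathrm H^{-1}}^2\le\|\nabla\psi\|_2^2\le2\,\|\rho-\mu\|_{\mathrm H^{-1}}^2+C\,\W_1^2(\rho,\mu)$. With~\eqref{LSI}, \eqref{Micro} and~\eqref{Split}, this gives
\begin{equation}\label{Equiv}
\E_{K_0}\le C\,\F\,,\qquad\F\le\D+C\,(\Hh+\E_{K_0})\,.
\end{equation}
In particular, the energy
\begin{equation}\label{Energy}
\iint\big(1+|v|^2+V\big)\,f+\iint|x-y|^{2-d}\rho(x)\,\rho(y)
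\end{equation}
is bounded by $C\,(1+\F)$.

\subsection{Free energy solutions}\label{Sec:Sol}

A \emph{free energy solution} is a function $f\ge0$ of mass $M$, weakly continuous in time with values in $\mathrm L^1$, with $\F(0)<\infty$ and with the following three properties.

\smallskip\noindent$\rhd$ \emph{Free energy inequality:}
\begin{equation}\label{S1}\tag{S1}
\F(t)+\gamma\int_s^t\D\le\F(s)\quad\mbox{for all}\quad0\le s\le t\,.
\end{equation}
$\rhd$ \emph{Balance of mass and momentum:} $\partial_t\rho+\nabla\cdot j=0$ and, for any $\zeta\in C_c^\infty(\R^d;\R^d)$,
\begin{equation}\label{S2}\tag{S2}
\Big(\frac d{dt}+\gamma\Big)\int j\cdot\zeta=\int P:\nabla\zeta-\int\rho\,\zeta\cdot\nabla V-\B(\rho,\rho;\zeta)\,.
\end{equation}
$\rhd$ \emph{Renormalization:} if $U\in C^2(\R^d)$ and if $\beta\in C^2([0,\infty))$ is constant near infinity, then $g=f\,e^{U(x)}/\M(v)$ satisfies, with $W=V+\phi$,
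\begin{multline}\label{S3}\tag{S3}
\big(\partial_t+v\cdot\nabla_x-\nabla W\cdot\nabla_v\big)\beta(g)+v\cdot\nabla(W-U)\,g\,\beta'(g)\\
=\gamma\,(\Delta_v-v\cdot\nabla_v)\,\beta(g)-\gamma\,\beta''(g)\,|\nabla_vg|^2\,.
\end{multline}

The equations hold in the sense of distributions. By truncation and~\eqref{Energy}, the identity~\eqref{S2} extends to all smooth $\zeta$ with a bounded gradient. We shall often use the following consequence of~\eqref{S1}: $\F$ is nonincreasing and $\int_s^\infty\D\le\Gamma\,\F(s)$.

\section{Hypocoercivity in Wasserstein distance}\label{Sec:Abstract}

In this section we only use the balance of mass and momentum, the weak continuity of $f$, and a bound on~\eqref{Energy} over the time interval.

Let $\eta$ be the probability density proportional to $\exp(-\sqrt{1+|z|^2})$. For $r\in(0,1]$, set $\eta_r=r^{-d}\eta(\cdot/r)$ and write $g^r=\eta_r*g$ for the convolution in $x$. We have
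\begin{equation}\label{Harnack}
|\nabla\eta_r|\le\eta_r/r\,,\qquad\eta_r(z+h)\ge e^{-|h|/r}\,\eta_r(z)\,.
\end{equation}
The density $\rho^r$ is positive. We define $u=j^r/\rho^r$ and $\sP=P^r-\rho^r\,u\otimes u\ge0$. Jensen's inequality gives $\int\rho^r|u|^2\le\int|j|^2/\rho$.

Given a functional $\G$ with values in $[0,\infty]$ on the densities of mass $M$, let
\[
\Psi(\rho):=\inf_\nu\Big\{\tfrac12\,\W_2^2(\rho,\nu)+\G(\nu)\Big\}\,,\qquad y(t):=\Psi\big(\rho^r(t)\big)\,.
\]
Assume that at each time $y$ is finite and the infimum is attained at some $\nu$. By the theorems of Brenier and McCann~\cite[Chapters~2 and~4]{Vi}, the optimal map $T$ from $\rho^r$ to $\nu$ is the gradient of a convex function, and
\begin{equation}\label{MA}
\rho^r=\nu(T)\,\det\nabla T\quad\mbox{a.e.}
\end{equation}
Here $\nabla T$ is the absolutely continuous part of the nonnegative matrix-valued measure $DT$. We set $\xi(x)=x-T(x)$ and $\zeta=\xi^r$, so that $\nabla\zeta\le\Id$, and we define
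\[
\Z:=\int\Big(\rho^r|u|^2+\sP:(\Id-\nabla T)\Big)-\int\rho\,\zeta\cdot\nabla V-\B(\rho,\rho;\zeta)\,.
\]
The next lemma adapts the acceleration inequality of~\cite{Lu} to moving targets and weak solutions.

\begin{lemma}\label{Lem:Abstract}
Assume that either $\xi$ or $T$ is bounded, uniformly on $[t_1,t_2]\times\R^d$. If $\mathsf z\in\mathrm L^1(t_1,t_2)$ and $\mathsf z\le-\,\Z$ a.e., then
\[
\int_{t_1}^{t_2}\mathsf z\le(1+\gamma)\,y(t_1)+y(t_2)+\sup_{[t_1,t_2]}\int\frac{|j|^2}\rho\,.
\]
\end{lemma}

\begin{proof}
We test~\eqref{S2} with translates of $\eta_r$. This shows that $u$ is locally Lipschitz in $(t,x)$ and that $a:=\partial_tu+(u\cdot\nabla)u$ satisfies
\begin{equation}\label{Acc}
\int\rho^ra\cdot w=-\int w\cdot(\nabla\cdot\sP)-\int\rho\,w^r\cdot\nabla V-\B(\rho,\rho;w^r)-\gamma\int j^r\cdot w
\end{equation}
for any bounded measurable field $w$. Indeed, $\|\nabla\sP\|_1\le C\,r^{-1}\iint|v|^2f$ and $\|\nabla w^r\|_\infty\le\|w\|_\infty/r$ by~\eqref{Harnack}. For the same reason, $\rho^ra$ is bounded in $\mathrm L^1$ uniformly in time.

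By the superposition principle~\cite[Theorem~8.2.1]{AGS}, there is a measure $\mathbb P$ of mass $M$ on the solutions of $\dot X=u(t,X)$ whose time marginals are $\rho^r(t)$. Then $\ddot X=a(t,X)$ belongs to $\mathrm L^1(dt\,d\mathbb P)$. Fix $t$, and let $\nu$, $T$ and $\xi$ be taken at time $t$. We have
\begin{equation}\label{Barrier}
y(t')\le\frac12\int\big|X(t')-T(X(t))\big|^2\,d\mathbb P+\G(\nu)\quad\forall\,t'\,,
\end{equation}
with equality at $t'=t$. Hence $y$ is Lipschitz and, for a.e.~$t$,
\begin{equation}\label{First}
y'=\int j^r\cdot\xi\,,\qquad|y'|\le y+\frac12\int\frac{|j|^2}\rho\,.
\end{equation}
Write $\delta_h^2g=h^{-2}\big(g(t+h)+g(t-h)-2\,g(t)\big)$. By~\eqref{Barrier},
\begin{equation}\label{Second}
\delta_h^2y\le\int\xi(X(t))\cdot\delta_h^2X\,d\mathbb P+\frac1{2h^2}\sum_\pm\int|X(t\pm h)-X(t)|^2\,d\mathbb P\,.
\end{equation}

If $\xi$ is bounded, the right-hand side is $\int\rho^r(a\cdot\xi+|u|^2)$ up to an error which tends to $0$ in $\mathrm L^1_{\rm loc}(dt)$ as $h\to0$. We apply~\eqref{Acc} with $w=\xi$. Since $\sP\ge0$ and the singular part of $D\xi$ is nonpositive, an integration by parts gives $-\int\xi\cdot(\nabla\cdot\sP)\le\int\sP:(\Id-\nabla T)$. Hence $\delta_h^2y\le\Z-\gamma\,y'+o(1)$.

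If $T$ is bounded, the right-hand side of~\eqref{Second} equals $\delta_h^2q-\int T(X(t))\cdot\delta_h^2X\,d\mathbb P$, where $q=\frac12\int|x|^2\rho^r$. We have $q'=\int j\cdot x$, and~\eqref{S2} with the field $x$ gives
\[
q''+\gamma\,q'=\int\big(\rho^r|u|^2+\tr\sP\big)-\int\rho\,x\cdot\nabla V-\B(\rho,\rho;x)\,.
\]
Using~\eqref{Acc} with $w=-T$, we reach the same conclusion.

In both cases $y''+\gamma\,y'\le-\,\mathsf z$ in the sense of distributions. We conclude by integrating and using~\eqref{First}.
\end{proof}

\section{Proof of the main result}\label{Sec:Proof}

In this section $f$ is a free energy solution and $0\le s\le t<\infty$. On $[s,t]$, the supremum in Lemma~\ref{Lem:Abstract} is at most $2\,\F(s)$.

\subsection{Concentration of the electrostatic energy}

The repulsion may produce almost no stress in one direction, as for a thin charged plate. The following lemma says that this cannot happen in two directions at once.

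\begin{lemma}\label{Lem:Rank2}
Let $d\ge2$ and let $\Pi$ be an orthogonal projection of rank two. If $g\ge0$ is integrable and supported in a cube of side $r$, then
\[
\iint\frac{|\Pi(x-y)|^2}{|x-y|^d}\,g(x)\,g(y)\,dx\,dy\ge c\,r^{2-d}\Big(\int g\Big)^2\,.
\]
\end{lemma}

\begin{proof}
This is an equality if $d=2$. Let $d\ge3$. By monotone convergence we may assume that $g$ is bounded. The kernel is $-\frac1{d-2}\,\Pi z\cdot\nabla|z|^{2-d}$, so its Fourier transform is a positive multiple of
\[
\nabla_p\cdot\frac{\Pi p}{|p|^2}=2\,\frac{|p-\Pi p|^2}{|p|^4}\ge0\,.
\]
We apply Plancherel's formula and keep only the frequencies $|p|\le c/r$, on which $|\hat g|\ge\frac12\int g$.
\end{proof}

\begin{proposition}\label{Prop:Gain}
Let $d\ge2$ and $r\in(0,1]$. Divide $\R^d$ into cubes $Q$ of side $r$, and set
\[
m_Q=\int_Q(\rho-K_0)_+\,,\qquad\mathcal R_r=r^{1-d}\sum_Qm_Q^{\,2+\frac1{d-1}}\,.
\]
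Then $\int_s^t\mathcal R_r\le C\,\big(\int_s^t\F+\Gamma\,\F(s)\big)$, where $C$ does not depend on $r$.
\end{proposition}

\begin{proof}
We split $\rho$ at the level $K=K_0$ and write $m=m_{K_0}$, so that $m\le C\,\F$. Let $\G(\nu)=0$ if $\nu\le2K_0$, and $\G(\nu)=\infty$ otherwise. A minimizer $\nu$ exists by weak lower semicontinuity.

\step1{The projection moves little mass} We use a known saturation property, see~\cite{DMSV}. If $(x,x')$ is in the support of the optimal plan, then $\nu=2K_0$ a.e.~in $B(x,|x-x'|)$. Otherwise a small part of the mass sent from near $x$ to near $x'$ could be sent to a closer, unsaturated set, at a lower cost.

Let $\Omega$ be the union of these open balls. Since $\nu$ has mass $M$, we have $|\Omega|<\infty$ and $\|\xi\|_\infty\le C$. Outside $\Omega$ we have $\xi=0$, hence $\nabla T=\Id$, a.e. In particular $T^{-1}(\Omega)\subset\Omega$ up to a null set, and
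\[
2K_0\,|\Omega|=\int_\Omega\nu\le\int_\Omega\rho^r\le K_0\,|\Omega|+\int(\rho^r-K_0)_+\le K_0\,|\Omega|+m\,.
\]
It follows that $|\Omega|\le m/K_0$, $\int_\Omega\rho^r\le2\,m$ and $y\le C\,\F$.

\step2{Error terms} Let $\omega=\eta_r*\mathbf 1_\Omega$. Then $|\zeta|\le C\,\omega$ and $\|\omega\|_1\le C\,\F$. By~\eqref{Micro}, \eqref{V1} and~\eqref{Young},
\[
\int\Big(\rho^r|u|^2+\sP:(\Id-\nabla T)\Big)-\int\rho\,\zeta\cdot\nabla V\le2\,\F+C\iint\omega\,\big(1+|v|^2+V\big)f\le C\,\F\,.
\]
Since $\rho_2\le K_0$ has mass at most $M$, both $\nabla G*\rho_2$ and $|z|^{2-d}*\rho_2$ are bounded by a constant. Hence $|\B(\rho_2,\rho_2;\zeta)|\le C\,\|\zeta\|_1\le C\,\F$ and, by~\eqref{Rep}, $\B(\rho_1,\rho_2;\zeta)\ge-\,C\,m$. Altogether,
\[
-\,\Z\ge\B(\rho_1,\rho_1;\zeta)-C\,\F\,.
\]

\step3{Expansion in two directions} Let $N=\Id-\nabla\zeta=\eta_r*DT$, with eigenvalues $n_1\ge\dots\ge n_d\ge0$. Since $\xi$ is bounded, $n_1\le C/r$. By the concavity of $\det^{1/d}$, \eqref{MA} and~\eqref{Harnack},
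\[
(\det N)^{1/d}\ge\eta_r*(\det\nabla T)^{1/d}\ge c\,\eta_r*(\rho^r)^{1/d}\ge c\,(\rho^r)^{1/d}\,.
\]
At the center of a cube $Q$ we have $\rho^r\ge c\,r^{-d}m_Q$, and therefore $n_2^{d-1}\ge\det N/n_1\ge c\,r^{1-d}m_Q$. Using~\eqref{Harnack} again, we find a projection $\Pi_Q$ of rank two such that
\[
N\ge c\,r^{-1}\,m_Q^{1/(d-1)}\,\Pi_Q\quad\mbox{on}\quad Q\,.
\]
Let $z=x-x'$ and let $\overline N\ge0$ be the average of $N$ on the segment $[x,x']$. Then
\[
\B(\rho_1,\rho_1;\zeta)=\frac1{2\,|\mathbb S^{d-1}|}\iint\frac{z\cdot\overline Nz-|z|^2}{|z|^d}\,\rho_1(x)\,\rho_1(x')\,dx\,dx'\,.
\]
In the first term, we keep only the pairs which lie in the same cube and apply Lemma~\ref{Lem:Rank2}. The second term is bounded by $C\,(\E_{K_0}+m^2)\le C\,\F$, according to~\eqref{Equiv}. Hence $-\,\Z\ge c\,\mathcal R_r-C\,\F$, and Lemma~\ref{Lem:Abstract} concludes the proof.
\end{proof}

\begin{corollary}\label{Cor:Tails}
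Let $d\ge1$. We have
\begin{equation}\label{FH}
\int_s^t\F\le C\,\Big(\int_s^t\Hh+\Gamma\,\F(s)\Big)\,.
\end{equation}
Moreover, for any $\epsilon>0$ there are $K_\epsilon\ge K_0$ and $\delta_\epsilon>0$ such that
\begin{equation}\label{Tails}
\int_s^t\E_K\le\epsilon\,\Big(\int_s^t\Hh+\Gamma\,\F(s)\Big)
\end{equation}
holds if $K=K_\epsilon$, and also if $K=K_0$ and $\F(s)\le\delta_\epsilon$.
\end{corollary}

\begin{proof}
We claim that for any $K\ge K_0$ and any dyadic $r_0\le1$,
\begin{equation}\label{Dyadic}
\int_s^t\E_K\le C\,r_0^{1/(2d)}\Big(\int_s^t\F+\Gamma\,\F(s)\Big)+C\,r_0^{1-d}\int_s^tm_K^2\,.
\end{equation}
If $d=1$, this is clear because $\mathsf k$ is bounded. If $d\ge2$, then
\[
\mathsf k(z)\le C\,r_0^{1-d}+C\sum_{r\le r_0}r^{2-d}\,\mathbf 1_{|z|\le r}\,,
\]
where the sum runs over dyadic $r$. Since $(\rho-K)_+\le(\rho-K_0)_+$, the scale $r$ contributes at most $C\,r^{2-d}\sum_Qm_Q^2$ to $\E_K$. Distinguishing the cubes with $m_Q\le r^{d-3/2}$ from the others, we get
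\[
r^{2-d}\sum_Qm_Q^2\le r^{1/2}\,m_{K_0}+r^{1/(2d-2)}\,\mathcal R_r\,.
\]
Summing over $r$, we deduce~\eqref{Dyadic} from Proposition~\ref{Prop:Gain}.

To prove~\eqref{FH}, we combine~\eqref{Equiv}, \eqref{Dyadic} and $m_{K_0}^2\le C\,\Hh$, and take $r_0$ small. To prove~\eqref{Tails}, we insert~\eqref{FH} in~\eqref{Dyadic} and fix $r_0$ small in terms of $\epsilon$. We then use the bounds $m_K^2\le4M\Hh/\log(2K/K_0)$ and $m_{K_0}^2\le C\,\F(s)\,\Hh$, which follow from~\eqref{Split}.
\end{proof}

\subsection{Macroscopic coercivity}

\begin{proposition}\label{Prop:Macro}
There are positive constants $C_1$ and $\delta$ such that
\begin{align}
\int_s^t\F&\le C_1\,\Gamma\,\F(s)+C_1\int_s^t\dd(\rho,\mu)\,,\label{Garding}\\
\int_s^t\F&\le C_1\,\Gamma\,\F(s)\quad\mbox{if}\quad\F(s)\le\delta\,.\label{Small}
\end{align}
\end{proposition}

\begin{proof}
We treat the two estimates together, with a parameter $\iota$ equal to $0$ for~\eqref{Garding} and to $1$ for~\eqref{Small}. Let $\ell\in(0,1]$ and $K\ge K_0$, and define
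\[
\psi_\ell=G_\ell*(\rho-\mu)\,,\quad U=W_\star+\iota\,\psi_\ell\,,\quad\G_0(\nu)=\Hh(\nu|\mu)+\frac\iota2\,\I(\nu-\mu)\,.
\]
Let $\mu_U$ be the density of mass $M$ proportional to $e^{-U}$. We have
\[
\|\psi_\ell\|_\infty\le A_\ell\,\W_1(\rho,\mu)\le C_\ell\sqrt\Hh\,,\qquad\|\nabla\psi_\ell\|_\infty\le A_\ell\,\dd(\rho,\mu)\,,
\]
and $\Hess\,U\ge-\,\kappa\,\Id$ with $\kappa=\kappa_\star+2\,\iota\,MA_\ell$.

If $\iota=1$, we assume that $\F(s)$ is so small that $\|\psi_\ell\|_\infty\le\frac12$ on $[s,t]$. By the Holley-Stroock lemma~\cite{BGL}, $\mu_U$ then satisfies~\eqref{LSI} with the constant $\lambda_0=\lambda_\star/e$, for both values of $\iota$. We set
\[
\tau=(1+2\,\kappa+2\,\lambda_0)^{-1}\,.
\]
This number does not depend on $\ell$ when $\iota=0$. Let $\Psi$ be associated with $\G=\tau\,\G_0$, and let $\Psi_\Lambda$ be defined in the same way with the additional constraint that $\nu$ is supported in $\overline B_\Lambda$. By~\eqref{Long}, $\Psi(\rho)\le\tau\,\G_0(\rho)\le\F$. By truncating competitors, we see that $\Psi_\Lambda$ decreases to $\Psi$ as $\Lambda\to\infty$.

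\step1{Gain of one minimization step} As in the theory of mean field Langevin dynamics (see~\cite{CLRW}), we freeze the potential. Expanding the quadratic form, we get
\begin{equation}\label{Frozen}
\G_0(\rho)-\G_0(\nu)=\Hh(\rho|\mu_U)-\Hh(\nu|\mu_U)-\frac\iota2\,\I(\nu-\rho)\,.
\end{equation}
The choice $\nu=\mu$ shows that $\Hh\le\Hh(\rho|\mu_U)$.

Let $\nu$ now be the value at time $\tau$ of the Wasserstein gradient flow of $\Hh(\cdot|\mu_U)$ starting from $\rho$, and let $\mathsf g=\Hh(\rho|\mu_U)-\Hh(\nu|\mu_U)$. Along this flow, the squared metric speed and the rate of decrease of the entropy both equal the Fisher information~\cite[Chapter~11]{AGS}. Hence
\[
\W_2^2(\rho,\nu)\le\tau\,\mathsf g\,,\qquad\mathsf g\ge\big(1-e^{-2\lambda_0\tau}\big)\,\Hh(\rho|\mu_U)\ge\lambda_0\,\tau\,\Hh\,.
\]
Using~\eqref{Frozen}, \eqref{Long} and $\iota\,MA_\ell\,\tau\le\frac14$, we obtain
\begin{equation}\label{JKO}
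\G_0(\rho)-\frac{\Psi(\rho)}\tau\ge\mathsf g-\frac{\mathsf g}2-\frac{\mathsf g}8\ge\frac{\lambda_0\,\tau}4\,\Hh\,.
\end{equation}

\step2{Pressure and regular forces} From now on, $\nu$ is a minimizer for $\Psi_\Lambda(\rho^r)$. It exists by weak lower semicontinuity, and $|T|\le\Lambda$. Let $\sw=\W_2(\rho^r,\nu)$, so that $\int\rho\,|\zeta|^2\le\sw^2$.

A probability density on $\R^d$ with mean $u$, covariance $\Sigma$ and entropy $H$ relative to $\M$ satisfies $2H\ge|u|^2+\tr\Sigma-d-\log\det\Sigma$. For any matrix $A>0$, we also have $\Sigma:A\ge d+\log\det\Sigma+\log\det A$. Therefore
\[
|u|^2+\Sigma:(\Id-A)\le2H-\log\det A\,.
\]
As in~\cite{Lu,LiLu}, we apply this to $f^r(x,\cdot)/\rho^r(x)$ with $A=\nabla T(x)$. Since $\Hh_v$ decreases under convolution, \eqref{Micro} and~\eqref{MA} give
\begin{equation}\label{Pressure}
\int\Big(\rho^r|u|^2+\sP:(\Id-\nabla T)\Big)\le\D-\int\rho^r\log\rho^r+\int\nu\log\nu\,.
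\end{equation}
Next, we decompose the force as
\[
\int\rho\,\zeta\cdot\nabla V+\B(\rho,\rho;\zeta)=\int\rho\,\zeta\cdot\nabla U+(1-\iota)\int\rho\,\zeta\cdot\nabla\psi_\ell+\mathsf J\,,
\]
where $\mathsf J=\B_\ell(\rho,\rho;\zeta)-\int\rho\,\zeta\cdot\nabla S_\ell*\mu$. By semiconvexity,
\[
\nabla U(x)\cdot\xi(x')\ge U(x)-U\big(T(x')+x-x'\big)-\tfrac\kappa2\,|\xi(x')|^2\,.
\]
We integrate this against $\rho(x)\,\eta_r(x-x')$. Since $|T|\le\Lambda$ and $\nabla U$ has polynomial growth,
\[
\int\rho\,\zeta\cdot\nabla U\ge\int(\rho-\nu)\,U-\frac\kappa2\,\sw^2-C_{\Lambda,\ell}\,r\,.
\]
We now use~\eqref{Pressure}, \eqref{Frozen}, the identity $\tau\,\G_0(\nu)=\Psi_\Lambda(\rho^r)-\frac12\,\sw^2$ and $\kappa\,\tau\le\frac12$. This gives
\begin{equation}\label{MainZ}
-\,\Z\ge\G_0(\rho)-\frac{\Psi_\Lambda(\rho^r)}\tau+\frac{\sw^2}{4\,\tau}-\D-(1-\iota)\,C_\ell\,\sw\,\dd(\rho,\mu)+\mathsf J-o_r\,,
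\end{equation}
where $o_r=\int\rho\log\rho-\int\rho^r\log\rho^r+C_{\Lambda,\ell}\,r$. As $r\to0$, $o_r$ remains bounded on $[s,t]$ and tends to $0$ at each time.

\step3{The singular part of the force} We have
\[
\mathsf J=\B_\ell(\rho_1,\rho_1;\zeta)+\int\rho\,\zeta\cdot\nabla S_\ell*(\rho_2-\mu)+\mathsf J'\,,\qquad\mathsf J':=\int\rho_2\,\zeta\cdot\nabla S_\ell*\rho_1\,.
\]
The first term is at least $-\,C\,\E_K$, by~\eqref{Rep}. The second one is at least $-\,CK\ell\,\sw\sqrt\Hh$, because~\eqref{Short} and~\eqref{Split} give
\[
\int\rho\,|\nabla S_\ell*(\rho_2-\mu)|^2\le K\ell^2\,\|\rho_2-\mu\|_2^2+m_K\,K^2\ell^2\le C\,K^2\ell^2\,\Hh\,.
\]
We estimate $\mathsf J'$ in two ways. If $\iota=1$, we take $K=K_0$ and use~\eqref{Short} to get $|\mathsf J'|\le C\,\sw\sqrt{\E_{K_0}}$. If $\iota=0$, we use~\eqref{Rep} and write
\[
\mathsf J'=2\,\B_\ell(\rho_1,\rho_2;\zeta)-\int\rho_1\,\zeta\cdot\nabla S_\ell*\rho_2\ge-\,C\,K\ell^2\,m_K-K\ell\,\sw\sqrt{m_K}\,.
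\]
All terms containing $\sw$ can be absorbed by $\sw^2/(4\tau)$ in~\eqref{MainZ}. Hence
\[
-\,\Z\ge\G_0(\rho)-\Psi_\Lambda(\rho^r)/\tau-\D-\mathsf E_\iota-o_r\,,
\]
where, with a constant $C_2$ which does not depend on $K$, $\ell$ or $\tau$,
\[
\mathsf E_0=C_2\,\E_K+C_2\,(K+K^2)\,\ell^2\,\Hh+C_\ell\,\dd(\rho,\mu)^2\,,\qquad\mathsf E_1=C_2\,\E_{K_0}+C_2\,\tau\,\ell^2\,\Hh\,.
\]

\step4{Choice of the parameters} We apply Lemma~\ref{Lem:Abstract}, let $r\to0$, and then let $\Lambda\to\infty$. By~\eqref{JKO} and $\Psi(\rho)\le\F$, we obtain
\[
\frac{\lambda_0\,\tau}4\int_s^t\Hh\le\int_s^t\mathsf E_\iota+C\,\Gamma\,\F(s)\,.
\]
In both cases we shall use~\eqref{Tails} with $\epsilon=\lambda_0\,\tau/(16\,C_2)$.

If $\iota=0$, then $\tau$ is already fixed. We take $K=K_\epsilon$, and then $\ell$ such that $(K+K^2)\,\ell^2\le\epsilon$. The terms in $\Hh$ are absorbed, and~\eqref{Garding} follows from~\eqref{FH} and $\dd\le2M$.

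If $\iota=1$, we first choose $\ell$ such that $C_2\,\ell^2\le\lambda_0/16$. This determines $\tau$ and $\epsilon$. We then choose $\delta\le\delta_\epsilon$ small enough to ensure that $\|\psi_\ell\|_\infty\le\frac12$, and~\eqref{Small} follows from~\eqref{FH}.
\end{proof}

\subsection{Solutions with a small dissipation}

\begin{proposition}\label{Prop:Weak}
For any $L>0$ and $\epsilon>0$, if $\F(s)\le L$, then
\[
\int_s^t\dd(\rho,\mu)\le\epsilon\,(t-s)+C_{L,\epsilon}\,\Gamma\,\F(s)\,.
\]
\end{proposition}

\begin{proof}
Let $t_\gamma=\max\{1,\gamma\}$ and $\se^2=t_\gamma\int_s^{s+t_\gamma}\D$. It is enough to prove that
\begin{equation}\label{Goal}
\dd\big(\rho(s),\mu\big)\le\epsilon+C_{L,\epsilon}\,\se^2\,.
\end{equation}
Indeed, \eqref{Goal} then holds at all later times, and we can integrate it using $t_\gamma^2/\gamma=\Gamma$ and~\eqref{S1}. We may assume that $\se\le1$. All constants in this proof may depend on $L$.

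Let $R\ge2$, $k\ge2$ and $\ell\le\frac12$. We set
\[
\bar\rho=\rho(s)\,,\quad U=V+G_\ell*\bar\rho\,,\quad Q_R=(-R,R)^d\,.
\]
By~\eqref{Micro}, we have $\dd(\rho,\bar\rho)\le\sqrt M\,\se$ on the time interval $[s,s+t_\gamma]$. On this interval, with $W=V+\phi$, it follows from~\eqref{Short} that
\begin{equation}\label{WU}
\|\nabla(W-U)\|_{\mathrm L^1(Q_R)}\le M\ell+C_{R,\ell}\,\se\,.
\end{equation}
We also have the following bounds, uniformly in $\ell$:
\begin{equation}\label{Unif}
e^{-U}\le C\,,\qquad\|\nabla U\|_{\mathrm L^1(Q_R)}\le C_R\,,\qquad\int\rho\,(\log\rho+U)_+\le C\,.
\end{equation}
They follow from $-\,C\,(1+|z|)\le G_\ell\le C\,(1+\mathsf k)$ and from the bounds on $\Hh$, $\int\rho\,V$ and $\|\rho\|_{\mathrm H^{-1}}$.

\step1{The renormalized density is almost constant} Take $\beta$ as in~\eqref{S3}, with $\beta(z)=z$ for $z\le k$ and $0\le\beta(z)\le\min\{z,2k\}$. Let $\langle\cdot\rangle$ be the time average with respect to the weight $t_\gamma^{-1}\varpi((\cdot-s)/t_\gamma)$, where $\varpi\in C_c^\infty(0,1)$ is a fixed probability density. We claim that $b:=\langle\beta(\rho\,e^U)\rangle$ satisfies
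\begin{equation}\label{Const}
\Big|\int b\,\nabla\cdot\zeta\Big|\le C_{R,k}\,\ell\,\|\zeta\|_\infty+C_{R,k,\ell}\,\se\,\|\zeta\|_{C^1}\quad\forall\,\zeta\in C_c^1(Q_R;\R^d)\,.
\end{equation}
To see this, we test~\eqref{S3} with the product of the weight by $\zeta(x)\cdot v\,\chi(v)$. Here $\chi\in C_c^\infty$ is fixed, radial, and such that $\int v\otimes v\,\chi\,dv=\Id$. On $Q_R\times\mathrm{supp}\,\chi$, by~\eqref{Micro} and the definition of $\D$,
\[
\big\|\beta(g)-\beta(\rho\,e^U)\big\|_1^2+\|\nabla_v\beta(g)\|_2^2+\big\|\beta''(g)\,|\nabla_vg|^2\big\|_1\le C_{R,k,\ell}\,\D\,.
\]
Moreover, the mean values of $\sqrt\D$ and $\D$ on $[s,s+t_\gamma]$ are at most $\se/t_\gamma$ and $\se^2/t_\gamma^2$.

In the first two terms of~\eqref{S3}, we may thus replace $\beta(g)$ by $\beta(\rho\,e^U)$. The time derivative then vanishes because $\int v\,\chi\,dv=0$, and the transport term gives $-\int b\,\nabla\cdot\zeta$. The term $\nabla W\cdot\nabla_v\beta(g)$ is $O(\se)$ because $\|\nabla W\|_{\mathrm L^2(Q_R)}\le C_R$. The right-hand side of~\eqref{S3} is $O(\se)$ because $\gamma\le t_\gamma$. The remaining term is estimated by~\eqref{WU} and $|g\,\beta'(g)|\le C_k$. This proves~\eqref{Const}.

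\step2{An approximate Poisson-Boltzmann equation} Fix a probability density $\omega\in C_c^\infty(Q_1)$ and let $\nu=\big(\int b\,\omega\big)\,e^{-U}$. Let $\varphi\in C_c^1(Q_R)$ with $|\varphi|\le1$. The function $h=\varphi\,e^{-U}-\omega\int\varphi\,e^{-U}$ has zero integral, and $\int b\,h=\int\varphi\,(b\,e^{-U}-\nu)$. Integrating in one variable after the other, we can write $h=\nabla\cdot\zeta$ with $\zeta\in C_c^1(Q_R;\R^d)$ and
\[
\|\zeta\|_\infty\le C_R\,\|h\|_\infty\le C_R\,,\qquad\|\zeta\|_{C^1}\le C_R\,\|h\|_{C^1}\,.
\]
By~\eqref{Unif}, we also have
\[
\big\|\langle\rho\rangle-b\,e^{-U}\big\|_1\le\Big\langle\int\rho\,\mathbf 1_{\{\log\rho+U>\log k\}}\Big\rangle\le\frac C{\log k}\,.
\]
Hence~\eqref{Const} gives
\[
\Big|\int\varphi\,(\bar\rho-\nu)\Big|\le\frac C{\log k}+C_{R,k}\,\ell+C_{R,k,\ell}\,\big(1+\|\nabla\varphi\|_\infty\big)\,\se\,.
\]
Let $\bar\rho_\ell=\theta_\ell*\bar\rho$ and $Q'=Q_{R-1}$. We take $\varphi=\theta_\ell*\big(\mathbf 1_{Q'}\,\mathrm{sign}(\bar\rho_\ell-\nu)\big)$. Since $\|\theta_\ell*\nu-\nu\|_{\mathrm L^1(Q')}\le C_{R,k}\,\ell$ by~\eqref{Unif}, we obtain
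\begin{equation}\label{PB}
\|\bar\rho_\ell-\nu\|_{\mathrm L^1(Q')}\le\frac C{\log k}+C_{R,k}\,\ell+C_{R,k,\ell}\,\se\,.
\end{equation}

\step3{Stability in $\mathrm L^1$} We use the classical contraction argument of~\cite{BS}. Let $\bar\psi=G*(\bar\rho_\ell-\mu)$. Then $\nu$ is a nonnegative multiple of $\mu\,e^{-\bar\psi}$, so $\varsigma=\mathrm{sign}(\mu-\nu)$ is a nondecreasing function of $\bar\psi$. By Kato's inequality,
\[
\int(\bar\rho_\ell-\mu)\,\varsigma=\int(-\Delta\bar\psi)\,\varsigma\ge0\,.
\]
There is no contribution from infinity: since $\bar\rho_\ell-\mu$ has zero integral, $\int_{B_n}|\nabla\bar\psi|=o(n)$ as $n\to\infty$, by scaling and dominated convergence. It follows that
\[
\int_{Q'}|\mu-\nu|=\int_{Q'}(\mu-\nu)\,\varsigma\le\|\bar\rho_\ell-\nu\|_{\mathrm L^1(Q')}+\int_{\R^d\setminus Q'}(\bar\rho_\ell+\mu)\,.
\]
Since the second moments are bounded, we deduce that
\[
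\dd(\bar\rho,\mu)\le M\ell+\|\bar\rho_\ell-\mu\|_1\le M\ell+2\,\|\bar\rho_\ell-\nu\|_{\mathrm L^1(Q')}+C\,R^{-2}\,.
\]
We insert~\eqref{PB} and choose $R$, $k$ and $\ell$, in this order. This gives $\dd(\bar\rho,\mu)\le\frac\epsilon2+C_{L,\epsilon}\,\se$, which implies~\eqref{Goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Main}}

Let $L=\max\{\delta,4MC_1\}$. Since $\F$ is nonincreasing, $\R^+$ splits into at most three intervals, on which $\F>L$, $\delta<\F\le L$ and $\F\le\delta$ respectively. If $[s,t]$ is contained in one of them, then
\[
\int_s^t\F\le C\,\Gamma\,\F(s)\,.
\]
In the first interval, this follows from~\eqref{Garding} and $C_1\,\dd\le2MC_1\le\F/2$. In the second one, it follows from~\eqref{Garding} and Proposition~\ref{Prop:Weak} with $\epsilon=\delta/(2\,C_1)$. In the third one, it is~\eqref{Small}.

Adding up, we find a constant $\lambda=\lambda(d,M,V)>0$ such that, with $A=\Gamma/\lambda$,
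\[
\Phi(s):=\int_s^\infty\F\le A\,\F(s)\quad\forall\,s\ge0\,.
\]
This means that $\Phi'\le-\,\Phi/A$, so $\Phi(s)\le A\,\F(0)\,e^{-s/A}$. If $t\ge A$, then $A\,\F(t)\le\Phi(t-A)$, which is~\eqref{Decay}. If $t\le A$, then~\eqref{Decay} follows from $\F(t)\le\F(0)$.\qed

\section{Diffusion limit and optimality}\label{Sec:Diff}

\begin{proof}[Proof of Corollary~\ref{Cor:Diff}]
If $f$ solves~\eqref{VPFPeps}, then $f(\varepsilon\,t,x,v)$ solves~\eqref{VPFP} with $\gamma=1/\varepsilon\ge1$. We apply~\eqref{Decay} at time $t/\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Opt}]
(i) If $\ddot X+\gamma\,\dot X+2\,X=0$, then $f_\star(x-X(t),v-\dot X(t))$ is a classical solution, with free energy $M\big(|X|^2+\frac12|\dot X|^2\big)$. One root of $z^2+\gamma\,z+2$ has a real part at least $-\min\{\gamma/2,4/\gamma\}$. For the corresponding solution, the exponential rate of decay of $\F$ is at most $8\min\{\gamma,1/\gamma\}$.

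(ii) The equilibrium exists by~\cite[Section~3.2]{ADLT}, and has a finite second moment. A suitable multiple of $(1+|x|)^{-d-2}\M(v)$ is an initial datum with the required properties. Assume that $\F(t)=O(t^{-p})$ with $p>1$. By~\eqref{S1},
\[
\int_{2^n}^{2^{n+1}}\sqrt\D\le\big(2^n\,\F(2^n)/\gamma\big)^{1/2}\,,
\]
so $\sqrt\D$ is integrable on $\R^+$. By the continuity equation and~\eqref{Micro}, the function $N_R=\int\min\{|x|,R\}^2\rho$ satisfies $|N_R'|\le2\sqrt{N_R\,\D}$. Since $\rho(t)\to\mu$ in $\mathrm L^1$, we get
\[
\sqrt{N_R(0)}\le\Big(\int|x|^2\mu\Big)^{1/2}+\int_0^\infty\sqrt\D
\]
for any $R>0$. This contradicts $\int|x|^2\rho(0)=\infty$.
\end{proof}

\section{Weak solutions in dimension \texorpdfstring{$d\le3$}{d<=3}}\label{Sec:Weak}

A \emph{bounded weak solution} is a distributional solution $f\ge0$ of~\eqref{VPFP}, weakly continuous in time with values in $\mathrm L^1$, with the following properties on each bounded time interval: $\|f\|_\infty$ and $\iint(1+|v|^2+V)f$ are bounded, and $\nabla_vf\in\mathrm L^2(dt\,dx\,dv)$. These are the solutions given by the classical regularization of the Poisson kernel, for bounded data with finite energy; see~\cite{Vic} for the case without confinement.

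\begin{proof}[Proof of Corollary~\ref{Cor:Weak}]
We work on a bounded time interval, and the constants may now depend on $f$, on $\gamma$ and on the interval.

We have $(\partial_t+v\cdot\nabla_x)f=\nabla_v\cdot\mathsf F$, where $\mathsf F$ and $\nabla_vf$ are in $\mathrm L^2_{\rm loc}$. By mollification and the commutator lemma of~\cite{DL}, $f$ is continuous in time with values in $\mathrm L^2_{\rm loc}$, and the chain rule holds for $C^2$ functions of $(x,v,f)$. This gives~\eqref{S3}.

By the usual interpolation, $\rho$ is bounded in $\mathrm L^{1+2/d}$ and $\int|v|f\,dv$ is bounded in $\mathrm L^{(d+2)/(d+1)}$. Hence $|\nabla G|*\rho$ is bounded in $\mathrm L^p+\mathrm L^\infty$, with $p=15/4$ if $d=3$ and any $p<\infty$ if $d\le2$. In particular, $\rho\,|\nabla G|*\rho$ is integrable and~\eqref{Energy} is bounded. We obtain the continuity equation and~\eqref{S2} by truncation in $v$.

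Next we claim that $|v|\,|\nabla\phi|\,f$ is integrable in $(t,x,v)$. If $d\le2$, this follows from the above bounds. If $d=3$, we use the estimate $\rho\in\mathrm L^2(dt\,dx)$, which Z.~Wang~\cite{Wa} derived for the Vlasov-Poisson system from Serre's inequality. In our setting it follows from Lemma~\ref{Lem:Abstract}, applied with a fixed target $\nu$ equal to the characteristic function of a ball of volume $M$. Indeed, by~\eqref{V1} and~\eqref{Rep}, we have $-\,\Z\ge\int\sP:\nabla T-C$ uniformly in $r$. A probability density bounded by $H$ has a covariance with determinant at least $c\,H^{-2}$, so $\det\sP\ge c\,(\rho^r)^5$. By~\eqref{MA},
\[
\sP:\nabla T\ge3\,(\det\sP\,\det\nabla T)^{1/3}\ge c\,(\rho^r)^2\,.
\]
Thus $\rho\in\mathrm L^2(dt\,dx)$ and $\nabla\phi\in\mathrm L^2_t\mathrm L^6_x$. Since $\int|v|f\,dv$ is bounded in $\mathrm L^{6/5}$, the claim follows.

Let $E=\frac12|v|^2+V$, and let $\chi$ be a smooth cut-off function. We test the equation with $E\,\chi(E/R)$ and let $R\to\infty$. We also differentiate $\int\rho\,G_\ell*\rho$ and let $\ell\to0$. By the claim, both limits are justified, and the terms $\int j\cdot\nabla\phi$ cancel:
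\[
\frac d{dt}\Big(\iint E\,f+\frac12\int\rho\,\phi\Big)=\gamma\,\Big(d\,M-\iint|v|^2f\Big)\,.
\]
Finally, we apply the chain rule to $f\log(f+\epsilon)\,\chi(E/R)$ and let $R\to\infty$, then $\epsilon\to0$. The second derivative of $z\log(z+\epsilon)$ increases to $1/z$, so that
\[
\frac d{dt}\iint f\log f=\gamma\,\Big(d\,M-\iint\frac{|\nabla_vf|^2}f\Big)\,.
\]
The sum of these two identities is~\eqref{S1}, with equality.
\end{proof}

We end with two remarks on what is left open.
\begin{itemize}
\item[(i)] If $1<\alpha<2$, Proposition~\ref{Prop:Opt} rules out exponential decay for general data with finite free energy. It does not rule it out under the stronger condition $\|h_0\|<\infty$ of~\cite{ADLT}. For such data and $d\ge2$, we have no result on the nonlinear problem, and we do not improve on the linear estimate of~\cite{ADLT} in this range of $\alpha$.
\item[(ii)] If $d\ge4$, Theorem~\ref{Thm:Main} applies to every free energy solution, but we do not prove that such solutions exist for general large data. The difficulty is to pass to the limit in~\eqref{S1} and~\eqref{S2} along a regularization.
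\end{itemize}

\end{document}
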